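\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Dynamics of a quantum Coulomb gas]{Lieb-Robinson bounds and infinite-volume dynamics\\ for a quantum Coulomb gas in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the infinite-volume dynamics of a charge-symmetric Fermi gas in $\R^3$ at every positive temperature and chemical potential. The pair potential is smooth and equals the unscreened Coulomb potential outside a ball. There is no ultraviolet cutoff and no small parameter. Every limit of Gibbs states is a KMS state for this dynamics, and all time-dependent correlation functions converge. The proof gives a Lieb-Robinson bound with an almost logarithmic light cone, although the interaction is not integrable.
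\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to define the time evolution of an infinite quantum system with Coulomb forces. The particles are fermions of equal mass with charges $e_i=\pm1$, and the Hamiltonian is the Schr\"odinger operator
\begin{equation}\label{eq:intro}
\sum_i\big(-\Delta_i+V(x_i)\big)+\sum_{i<j}e_ie_jW(x_i-x_j),\qquad x_i\in\R^3 .
\end{equation}
The potential $W$ is smooth and positive definite, and $W(x)=1/|x|$ outside a ball. For example, the charge of each particle may be spread over a small ball.

The construction of dynamics for interacting continuum systems is an old problem; see \cite[Sec.~6.3]{BR} and \cite{Sakai}. Gebert, Nachtergaele, Reschke and Sims \cite{GNRS} solved it, by means of a Lieb-Robinson bound \cite{LR}, for fermions whose interaction is made locally bounded by smearing the field operators. Related regularized models are treated in \cite{NT,HLS,BDN}. Without the regularization, norm continuity in time fails \cite{S26}. Siebert \cite{S24} obtained a dynamics on an extension of the CAR algebra, and left open whether limits of trapped Gibbs states satisfy the KMS condition. Lemm, Lu and Singh \cite{LLS} recently proved a state-dependent Lieb-Robinson bound without regularization, for one-dimensional fermions with a smooth repulsive potential of finite range.

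The Coulomb potential presents a second obstacle, independent of the ultraviolet one. Even on a lattice, the general Lieb-Robinson bounds require a summable interaction \cite{HK}. For $1/|x|$ in three dimensions, neither the potential nor its first two derivatives are integrable. The static theory is well developed: the free energy exists \cite{LL}, and Fr\"ohlich and Park \cite{FP} used the sine-Gordon representation to study thermodynamic limits of charge-symmetric systems. The dynamical theory of charged fluids \cite{Martin}, on the other hand, takes the infinite-volume evolution for granted, and it has been argued that long-range forces bring variables at infinity into the evolution of local observables \cite{MS}. A classical Coulomb dynamics exists in one dimension \cite{MP}. We know of no construction of a Hamiltonian dynamics, classical or quantum, for a three-dimensional Coulomb gas of positive density.

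We confine the gas by a trapping potential and write $\tau_t$ for the Heisenberg evolution and $\rho$ for the Gibbs state. The following statements are made precise in Theorems \ref{thm:approx}, \ref{thm:LR} and \ref{thm:main}.

\medskip\noindent
\textbf{Lieb-Robinson bound for the Coulomb gas.}
\emph{Let $f,g$ be smooth with compact support, let $g_x=g(\cdot-x)$, and let $0<\delta<1$. Then
\[
\|\{\tau_t(a(f)),a^*(g_x)\}\rho^{1/2}\|_2\to0\qquad(|x|\to\infty),
\]
uniformly in the size of the trap and in $|t|\le(\log|x|)^{1-\delta}$.}

\medskip\noindent
\textbf{Infinite-volume dynamics and the KMS condition.}
\emph{Let $\omega$ be any limit of the Gibbs states as the trap is removed. Then $\tau_t$ converges to a weakly continuous automorphism group of the von Neumann algebra generated by the local observables in the representation of $\omega$, and $\omega$ is a KMS state for this group. The group is the strong limit of one sequence of local dynamics, which depends on neither the temperature nor $\omega$.}

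\medskip
The proof rests on a change of geometry. We show that the charge in a smoothly bounded region of size $r$ fluctuates by $O(r^{1/2})$. The Coulomb energy between the shells $|x|\sim2^k$ and $|x|\sim2^l$ is therefore of order $2^{-|k-l|/2}$. In the logarithmic radial coordinate, the gas thus resembles a chain with exponentially decaying couplings. Neighbouring shells are also coupled by a very large number of small-scale terms, among them the kinetic energy. A multiscale Lieb-Robinson bound shows that these terms are too slow to carry a signal across a shell.

Several ingredients are borrowed. Gaussian domination through the sine-Gordon representation comes from the theory of \cite{FP}. The use of a stationary state to justify a cutoff goes back to classical equilibrium dynamics \cite{MPP}, and truncated dynamics also underlie \cite{DLL,LLS}. Treating short and long scales in successive interaction pictures is a familiar device for power-law interactions \cite{FGCG,MKN}. Logarithmic shells recall Wilson's treatment of the Kondo problem \cite{Wilson}.

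Three restrictions should be kept in mind. We do not treat the singularity of point charges. We need charge symmetry, so jellium and ordinary matter are not covered. Finally, the dynamics is constructed for equilibrium states and their local perturbations, and not for arbitrary states of finite density.

\section{Model and statement of main results}

Let $\mathfrak F$ be the fermionic Fock space over $L^2(\R^3\times S)$, where $S=\{+1,-1\}\times\{1,\dots,\nu\}$ labels charge and spin. We suppress the label in $S$; sums and suprema over one-particle functions include it. For a function $u$ on $\R^3$ define the multiplication operators
\[
N(u)=\sum_iu(x_i),\qquad Q(u)=\sum_ie_iu(x_i)=\int u\dd Q ,
\]
and write $N(X)=N(1_X)$ for a set $X$. Let $\A(X)$ be the von Neumann algebra generated by the $a(f)$ with $f$ supported in $X$. Its even elements commute with $\A(Y)$ when $X\cap Y=\emptyset$. Let $B_R$ be the open ball of radius $R$ about the origin, and let $\mathfrak A$ be the norm closure of $\bigcup_R\A(B_R)$. This algebra contains the CAR algebra.

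\begin{assumption}[On $W$]\label{ass:W}
$W\in C^\infty(\R^3)$ is real, even and positive definite, and $W(x)=1/|x|$ outside a bounded set.
\end{assumption}

An example is $W=\chi*|x|^{-1}*\chi$, with $\chi\in C_c^\infty$ real, radial and of integral one. A coupling constant in front of $W$ can be absorbed in the units.

\begin{assumption}[On $V$]\label{ass:V}
A smooth real potential $V_0$ is given, bounded together with all its derivatives. Constants $v_0$ and $C_\alpha$ are fixed. A \emph{trap of radius $R$} is a smooth real $V$ such that
\begin{enumerate}
\item[(i)] $V=V_0$ on $B_R$;
\item[(ii)] $V+v_0\ge1$, and $|\partial^\alpha V|\le C_\alpha(V+v_0)^{1/2}$ for $\alpha\ne0$;
\item[(iii)] $\Tr e^{-\beta(-\Delta+V)}<\infty$ for all $\beta>0$.
\end{enumerate}
\end{assumption}

The chemical potential is included in $V_0$. For suitable constants, an example for every $R\geq 1$ is $V=V_0+|x|^2\vartheta(x/R)^2$, where $\vartheta$ is smooth, vanishes on $B_1$ and equals one outside $B_2$. Given a trap, put $h=-\Delta+V$ and
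\begin{equation}\label{eq:H}
H=\dG(h)+\frac12\iint W(x-y)\dd Q(x)\dd Q(y).
\end{equation}
This is \eqref{eq:intro} with the chemical potential shifted by $W(0)/2$. The interaction is nonnegative, and bounded for each particle number. So $H$ is self-adjoint and $Z=\Tr e^{-\beta H}$ is finite. We write
\[
\rho=Z^{-1}e^{-\beta H},\qquad\langle A\rangle=\Tr\rho A,\qquad\tau_t(A)=e^{itH}Ae^{-itH}.
\]
All moments of the total particle number are finite in $\rho$. The trace norm is $\|\cdot\|_1$, the Hilbert-Schmidt norm is $\|\cdot\|_2$, and
\[
|A|_\rho=\|A\rho^{1/2}\|_2=\langle A^*A\rangle^{1/2}.
\]

\subsection{Locality of the dynamics}

\begin{theorem}[Local approximation]\label{thm:approx}
Let $0<\delta<1$. There are bounded, even, self-adjoint operators $H_n\in\A(B_{4^n})$, $n\in\mathbb N$, depending only on $W$, $V_0$, $\nu$ and $\delta$, with the following property. Put $\tau^{(n)}_t(A)=e^{itH_n}Ae^{-itH_n}$. For all $\beta_0,s>0$ there is $C$ such that
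\begin{equation}\label{eq:approx}
\big\|\rho^{1/2}\big(\tau_t(A)-\tau_t^{(n)}(A)\big)\rho^{1/2}\big\|_1\le Cn^{-s}\|A\|
\end{equation}
for all $\beta\ge\beta_0$, all traps of radius at least $4^n$, all $A\in\A(B_{2^{n/2}})$ and all $|t|\le n^{1-\delta}$.
\end{theorem}

\begin{theorem}[Lieb-Robinson bound]\label{thm:LR}
Let $\beta>0$, $0<\delta<1$ and $f,g\in C_c^\infty$, and let $a^\#$ stand for $a$ or $a^*$. Then
\[
\lim_{|x|\to\infty}\ \sup\ \big|\{\tau_t(a(f)),a^\#(g(\cdot-x))\}\big|_\rho=0,
\]
where the supremum is over $|t|\le(\log|x|)^{1-\delta}$ and all traps of radius at least $2|x|$.
\end{theorem}

\subsection{The thermodynamic limit}

Fix $\beta>0$. Let $V_j$ be traps whose radii tend to infinity, with Gibbs states $\omega_j=\Tr(\rho_j\,\cdot\,)$ and dynamics $\tau^j_t$.

\begin{theorem}\label{thm:main}
The sequence $(\omega_j)$ has a subsequence that converges in norm on every $\A(B_R)$. Pass to any such subsequence. Let $\omega$ be its limit on $\mathfrak A$, with GNS triple $(\mathcal H,\pi,\Omega)$, and let $\mathfrak M=\pi(\mathfrak A)''$. There is a $\sigma$-weakly continuous group $(\alpha_t)_{t\in\R}$ of automorphisms of $\mathfrak M$ with the following properties.
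\begin{enumerate}
\item[(i)] For all $A_1,\dots,A_k\in\mathfrak A$ and $t_1,\dots,t_k\in\R$,
\[
\lim_{j\to\infty}\omega_j\big(\tau^j_{t_1}(A_1)\cdots\tau^j_{t_k}(A_k)\big)
=\big\langle\Omega,\alpha_{t_1}(\pi(A_1))\cdots\alpha_{t_k}(\pi(A_k))\Omega\big\rangle .
\]
\item[(ii)] For $A\in\mathfrak A$, the operators $\pi(\tau^{(n)}_t(A))$ converge strongly to $\alpha_t(\pi(A))$, uniformly on bounded time intervals.
\item[(iii)] The vector state of $\Omega$ is an $(\alpha,\beta)$-KMS state on $\mathfrak M$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(i) Time-dependent correlation functions always have limit points, from which a dynamics can be reconstructed on a possibly larger space \cite[Sec.~6.3]{BR}. The point of Theorem \ref{thm:main} is that no enlargement occurs. The evolved observables remain in $\mathfrak M$, and the static state $\omega$ determines all time-dependent correlations. This holds for charged fields as well as for neutral observables, and it does not require $\omega$ to be unique.

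(ii) Part (i) includes the evolution of the nonstationary states proportional to $\omega_j(B^*\,\cdot\,B)$ with $B\in\mathfrak A$.

(iii) The limit states have positive density. Indeed, \eqref{eq:EEB} with $A=a^*(f)$, together with \eqref{eq:comm}, bounds $\omega(a^*(f)a(f))$ from below uniformly over the translates of a given nonzero $f\in C_c^\infty$.

(iv) Charge symmetry is used only in Lemma \ref{lem:GD}. We do not expect the rate in \eqref{eq:approx} to be optimal for a fixed observable $A$.
\end{remarks}

\section{A priori bounds in the Gibbs state}

In this section and the next, $T=1/\beta\le1/\beta_0$. Constants $C$ may depend on $\beta_0$, on $\delta$, on the data in Assumptions \ref{ass:W} and \ref{ass:V}, and on the exponents $m$ and $s$. They do not depend on the trap or on $\beta$. For a multiplication operator $Y$ let $\|Y\|_{(m)}=\langle|Y|^m\rangle^{1/m}$. For $x\in\R^3$ we write $[x]=1+|x|$.

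\subsection{Gaussian domination and moments}

\begin{lemma}\label{lem:GD}
Let $\sigma\in C_c^\infty(\R^3)$ be real, $Y=Q(W*\sigma)$ and $v=\int\sigma\,(W*\sigma)$. Then
\begin{equation}\label{eq:GD}
\Tr e^{-\beta(H-Y)}\le Ze^{\beta v/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $H-Y+v/2=\dG(h)+I_\sigma$, where $I_\sigma\ge0$ is the interaction in \eqref{eq:H} with $\mathrm dQ$ replaced by $\mathrm dQ-\sigma\dd x$. Let $\xi_1,\dots,\xi_k$ be independent centred Gaussian fields with covariance $(\beta/k)W$ and continuous sample paths. Then $e^{-\beta I_\sigma/k}=\mathbb E\,e^{iQ(\xi_l)-i\int\sigma\xi_l}$. On $L^2(\R^3)$ put $G=\prod_le^{-\beta h/k}e^{i\xi_l}$. Since $h$ is real, the two signs of the charge contribute complex conjugate determinants:
\[
\Tr\big(e^{-\beta\dG(h)/k}e^{-\beta I_\sigma/k}\big)^k
=\mathbb E\Big[|\det(1+G)|^{2\nu}\,e^{-i\sum_l\int\sigma\xi_l}\Big].
\]
This expression is largest at $\sigma=0$. Now let $k\to\infty$. The Trotter formula converges for the trace in each particle sector, where $I_\sigma$ is bounded. By H\"older's inequality the sector traces are dominated by those of $e^{-\beta\dG(h)}$.
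\end{proof}

The source $Y$ in \eqref{eq:GD} does not commute with $H$, so the lemma is not yet a bound on the distribution of $Y$. The next lemma provides one.

\begin{lemma}\label{lem:moments}
With the same notation, let $D=N(|\nabla W*\sigma|^2)$. For $m\ge2$,
\[
\|Y\|_{(m)}^2\le Cm\max\big\{Tv,\ (v\|D\|_{(m/2)})^{1/2}\big\}.
\]
\end{lemma}

\begin{proof}
We may assume $v>0$, since otherwise $W*\sigma=0$. It suffices to bound $y=\|Y_+\|_{(m)}$, and we may assume $y^2\ge Tmv$. Put $F=(Y_+/y)^{m/2}$, so that $\langle F^2\rangle=1$, and consider the states
\[
\rho_1=F\rho F,\qquad\rho_2=\rho^{1/2}F^2\rho^{1/2}.
\]
They have the same nonzero eigenvalues and hence the same entropy. If $H\psi=E\psi$, then $\langle F\psi,HF\psi\rangle=E\|F\psi\|^2+\||\nabla F|\psi\|^2$, where $\nabla$ is the gradient in all particle positions. So the relative entropies satisfy
\[
S(\rho_1|\rho)=S(\rho_2|\rho)+\beta\langle|\nabla F|^2\rangle .
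\]
Moreover $S(\rho_2|\rho)\le\langle F^2\log F^2\rangle$. If $F^2=\sum_kc_k\Pi_k$ is a simple function, this follows from joint convexity applied to $\rho=\sum_k\rho^{1/2}\Pi_k\rho^{1/2}$. The general case follows by approximation and lower semicontinuity.

Let $\lambda>0$. The Gibbs variational principle for $H-\lambda Y$, tested with $\rho_1$, and \eqref{eq:GD} for $\lambda\sigma$ now give
\[
\lambda\langle F^2Y\rangle\le T\langle F^2\log F^2\rangle+\langle|\nabla F|^2\rangle+\lambda^2v/2 .
\]
Let $u=\langle F^2Y\rangle/y$, which is at least one. Jensen's inequality gives $\langle F^2\log F^2\rangle\le m\log u$. Since $|\nabla Y|^2=D$, H\"older's inequality gives $\langle|\nabla F|^2\rangle\le m^2\|D\|_{(m/2)}/(4y^2)$. Choose $\lambda=y/v$. Then $\lambda y\ge Tm$, so $\lambda yu-Tm\log u\ge\lambda y$. We obtain $y^2/(2v)\le m^2\|D\|_{(m/2)}/(4y^2)$.
\end{proof}

\subsection{Particle numbers and momenta}

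Fix $\chi\in C_c^\infty((-\pi,\pi)^3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]^3$. For $z,p\in\Z^3$ put
\[
\phi_p(x)=(2\pi)^{-3/2}e^{ip\cdot x},\qquad f_{z,p}=\chi(\cdot-z)\phi_p,\qquad
\varpi(P)=\sup_{z,\ |p|\ge P}|a(f_{z,p})|_\rho\le1 .
\]
If $w\in C_c^\infty$, then for all $p\in\R^3$ and all $s$,
\begin{equation}\label{eq:window}
|a(we^{ip\cdot x})|_\rho\le C\big(\varpi(|p|/2)+[p]^{-s}\big),
\end{equation}
where $C$ depends on $w$ through the diameter of its support and finitely many derivatives. To see this, cut $w$ into pieces supported where some $\chi(\cdot-z)$ equals one, and expand each piece times $e^{ip\cdot x}$ in a Fourier series. The coefficient of $f_{z,p'}$ decays rapidly in $|p-p'|$.

We shall use the energy-entropy inequality \cite[Thm.~5.3.15]{BR}
\begin{equation}\label{eq:EEB}
\beta\langle A^*[H,A]\rangle\ge\langle A^*A\rangle\log\frac{\langle A^*A\rangle}{\langle AA^*\rangle}.
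\end{equation}
For our $\rho$ it follows from Jensen's inequality in an eigenbasis of $H$, for all bounded $A$ with $|[H,A]|_\rho<\infty$.

\begin{proposition}\label{prop:local}
For all $m$ and $s$,
\begin{equation}\label{eq:local}
\sup_{z\in\Z^3}\|N(z+[-1,1]^3)\|_{(m)}\le C,\qquad\varpi(P)\le CP^{-s}.
\end{equation}
For $f\in C_c^\infty$ there is $C_f$ such that
\begin{equation}\label{eq:comm}
|[H,a^\#(f(\cdot-x))]|_\rho\le C_f
\end{equation}
whenever $V=V_0$ on the support of $f(\cdot-x)$.
\end{proposition}

\begin{proof}
Fix an integer $m\ge7$ and let $\Theta=1+\sup_z\|N(z+[-1,1]^3)\|_{(m)}$. This is finite. We bound the electric potential in terms of $\Theta$, then the momenta in terms of the potential, and finally $\Theta$ in terms of the momenta.

\emph{The potential.} Put $U(x)=Q(W(x-\cdot))$. Choose $\tilde\chi\in C_c^\infty((-\pi,\pi)^3)$ equal to one on the support of $\chi$. On the support of $\chi(\cdot-z)$ we have
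\[
U(x)=\sum_{k\in\Z^3}U_ke^{-ik\cdot x},\qquad U_k=Q(W*\sigma_k),\qquad
\sigma_k=(2\pi)^{-3}\tilde\chi(\cdot-z)e^{ik\cdot x}.
\]
Integration by parts gives $|W*\sigma_k|\le C[k]^{-s}$ and $|\nabla W*\sigma_k(x)|\le C[k]^{-s}[x-z]^{-2}$ for every $s$. Since $[x]^{-4}$ is integrable, Lemma \ref{lem:moments}, applied to real and imaginary parts, gives
\begin{equation}\label{eq:Uk}
\|U_k\|_{(2m)}\le C[k]^{-s}\Theta^{1/4}.
\end{equation}

Let $f$ have charge $e$, and let $Y=Q(u)$ with $u$ real and bounded. Then $Ya(f)=a(f)Y-e\,a(uf)$. Moving all factors $Y$ to the right, we find $|Y^ma(f)|_\rho\le\|f\|(\|Y\|_{(2m)}+\|u\|_\infty)^m$. Also $|Ya(f)|_\rho\le|Y^ma(f)|_\rho^{1/m}|a(f)|_\rho^{1-1/m}$, by H\"older's inequality. Hence for $\|f\|\le1$,
\begin{equation}\label{eq:Ua}
|U_ka(f)|_\rho\le C[k]^{-s}\Theta^{1/4}|a(f)|_\rho^{1-1/m}.
\end{equation}

\emph{The momenta.} For smooth $f$ of charge $e$, supported in the support of $\chi(\cdot-z)$,
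\begin{equation}\label{eq:pull}
[a(f),H]=a\big((h+\tfrac12W(0))f\big)+e\sum_kU_k\,a(e^{ik\cdot x}f).
\end{equation}
Take $f=f_{z,p}$, and put $\gamma=|a(f)|_\rho$ and $E=|p|^2+V(z)+v_0$. By Assumption \ref{ass:V}(ii),
\[
(h+\tfrac12W(0))f=Ef+E^{1/2}w\,e^{ip\cdot x},
\]
where $w$ is supported in $z+(-\pi,\pi)^3$ and has uniformly bounded derivatives. By \eqref{eq:EEB},
\[
\langle a^*(f)[a(f),H]\rangle\le T\gamma^2\log\gamma^{-2}\le\tfrac12E\gamma^2+Te^{-\beta E/2}.
\]
Insert \eqref{eq:pull}. Use \eqref{eq:window} for the term containing $w$, and use \eqref{eq:Ua} for the sum, which we split at $|k|=|p|/2$. With $\varpi=\varpi(|p|/2)$ this gives
\[
\tfrac12E\gamma^2\le C\gamma E^{1/2}\big(\varpi+[p]^{-s}\big)
+C\gamma\Theta^{1/4}\big(\varpi^{1-1/m}+[p]^{-s}\big)+Te^{-\beta E/2}.
\]
Since $E\ge|p|^2$, it follows for $P\ge1$ that
\begin{equation}\label{eq:rec}
\varpi(P)\le C\Big(P^{-1}\varpi(P/2)+\Theta^{1/4}P^{-2}\varpi(P/2)^{1-1/m}+\Theta^{1/4}P^{-s}\Big).
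\end{equation}
Put $P_0=\Theta^{1/8}$. Suppose $\varpi(P)\le C(P/P_0)^{-\kappa}$ for all $P>0$, with $0\le\kappa\le7m/4$. Then \eqref{eq:rec} gives the same bound with $\kappa+\frac14$ in place of $\kappa$ and a larger constant. Starting from $\kappa=0$, we reach
\begin{equation}\label{eq:varpi}
\varpi(P)\le C(P/P_0)^{-7m/4}.
\end{equation}

\emph{The exclusion principle.} We localize as in \cite{Lewin}. Adjoin a second fermion field $b$ in its vacuum state. For $f$ supported in $z+(-\pi,\pi)^3$ and $\chi_z=\chi(\cdot-z)$, put
\begin{equation}\label{eq:c}
c(f)=a(\chi_zf)+b\big((1-\chi_z^2)^{1/2}f\big).
\end{equation}
These operators satisfy the CAR, and $c(f)=a(f)$ if $f$ is supported in $z+[-1,1]^3$. So the number of $c$-particles commutes with $N(z+[-1,1]^3)$ and dominates it. The mode $\phi_p$ of the field $c$ is occupied with probability $|a(f_{z,p})|_\rho^2$. If no mode with $|p|>P$ is occupied, there are at most $C_1P^3$ such particles. Hence for $P\ge P_0$,
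\[
\operatorname{Prob}\big(N(z+[-1,1]^3)>C_1P^3\big)\le\sum_{|p|>P}|a(f_{z,p})|_\rho^2\le CP^3(P/P_0)^{-7m/2}.
\]
Multiply by $P^{3m}$ and sum over $P=2^lP_0$, $l\ge0$. The sum converges because $m>6$, and we get $\Theta^m\le CP_0^{3m+3}=C\Theta^{(3m+3)/8}$. Thus $\Theta\le C$. As $m$ is arbitrary, this and \eqref{eq:varpi} prove \eqref{eq:local}.

For \eqref{eq:comm}, cut $f$ into pieces of small support and apply \eqref{eq:Uk} and \eqref{eq:Ua} to \eqref{eq:pull} and its adjoint.
\end{proof}

\subsection{Charge fluctuations at all scales}

\begin{proposition}\label{prop:charge}
Let $r,r'\ge1$. Let $J(x,y)$ be smooth and supported in a product of two balls with radii $C_2r$ and $C_2r'$, and suppose that $|\partial_x^\alpha\partial_y^{\alpha'}J|\le C_{\alpha,\alpha'}r^{-|\alpha|}(r')^{-|\alpha'|}$ for all $\alpha,\alpha'$. Then for every $m$,
\[
\Big\|\iint J(x,y)\dd Q(x)\dd Q(y)\Big\|_{(m)}\le C(rr')^{1/2},
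\]
with $C$ independent of $r$, $r'$ and the centres of the balls.
\end{proposition}

\begin{proof}
Let $\varphi$ be real, smooth and supported in a ball of radius $Cr$, with $|\partial^\alpha\varphi|\le r^{-|\alpha|}$ for $|\alpha|\le4$. We claim that
\begin{equation}\label{eq:Qphi}
\|Q(\varphi)\|_{(m)}\le Cr^{1/2}.
\end{equation}
The function $\mu=-\Delta W/4\pi$ is smooth, even, compactly supported and of integral one. Put $\psi=2\varphi-\mu*\varphi$ and $\sigma=-\Delta\psi/4\pi$, so that $W*\sigma=\mu*\psi$. In Lemma \ref{lem:moments} we then have $v\le Cr$, and $\|D\|_{(m/2)}\le Cr^{-2}r^3$ by \eqref{eq:local}. Hence $\|Q(\mu*\psi)\|_{(m)}\le Cr^{1/2}$. The remainder $\varphi-\mu*\psi=(1-\mu*)^2\varphi$ is $O(r^{-4})$ and supported in a ball of radius $Cr$. By \eqref{eq:local} it contributes $O(r^{-1})$. This proves \eqref{eq:Qphi}.

Now expand $J$ in a Fourier series on a product of cubes with sides of order $r$ and $r'$, and multiply by smooth cutoffs at these scales. This writes $J$ as $\sum_lc_l\varphi_l(x)\varphi'_l(y)$, with $\varphi_l$ and $\varphi_l'$ as in \eqref{eq:Qphi} at the scales $r$ and $r'$, and with $\sum_l|c_l|\le C$. The Cauchy-Schwarz inequality completes the proof.
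\end{proof}

\section{A multiscale propagation bound. Proof of Theorem \ref{thm:approx}}

We may assume that $n$ is large, and set $H_n=0$ otherwise. The notation $O(n^{-\infty})$ means a bound $C_sn^{-s}$ for every $s$. Let $d$ be the distance defined by the line element $|\mathrm dx|/(1+|x|)$. In this section, diameters and the neighbourhoods $X^\ell=\{x:d(x,X)\le\ell\}$ refer to $d$.

\subsection{Decomposing and truncating the Hamiltonian}

Let $(\theta_k)_{k\ge0}$ be a smooth nonnegative partition of unity with $|\partial^\alpha\theta_k|\le C2^{-k|\alpha|}$, where $\theta_0$ is supported in $|x|\le2$ and $\theta_k$ in $2^{k-1}\le|x|\le2^{k+1}$ for $k\geq1$. Put $\tilde\theta_k=\sum_{|l-k|\le2}\theta_l$ and $W_r=\theta_{\log_2r}W$ for $r=1,2,4,\dots$. Let $\zeta\ge0$ be smooth and supported in $[-1,1]^3$, with $\sum_{z\in\Z^3}\zeta(\cdot-z)=1$. Then $H$ is the sum of the following terms. Each has a \emph{shell index} $k$ and a \emph{ratio} $M$.
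\begin{enumerate}
\item[(a)] The operators $\dG(t_{k,z})$, where $t_{k,z}=-\nabla\cdot u\nabla+uV$ with $u=\theta_k\zeta(\cdot-z)$. Here $M=2^{k+4}$.
\item[(b)] For $r\le2^{k+4}$ and $z\in\Z^3$, the operators
\[
\frac12\iint\theta_k(x)\tilde\theta_k(y)\,\zeta(x/r-z)\,W_r(x-y)\dd Q(x)\dd Q(y).
\]
Here $M=2^{k+4}/r$.
\item[(c)] For $l\ge k+3$, the operators $w_{k,l}=\iint\theta_k(x)\theta_l(y)W(x-y)\dd Q(x)\dd Q(y)$. Here $M=1$.
\end{enumerate}
The kernel in (b) has size $1/r$ and varies on the scale $r$. The kernel in (c) has size $2^{-l}$ and varies on the scales $2^k$ and $2^l$. Proposition \ref{prop:charge} therefore gives
\begin{equation}\label{eq:sizes}
\|w\|_{(m)}\le C\quad\text{for $w$ of type (b)},\qquad\|w_{k,l}\|_{(m)}\le C2^{-(l-k)/2}.
\end{equation}

We \emph{keep} all terms with $k\le n$, except the $w_{k,l}$ with $l-k>(\log n)^2$, which we \emph{drop}. Let $\varepsilon=\delta/400$. Each kept term is replaced by an even self-adjoint operator of norm at most $(nM)^\varepsilon$, as follows.

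A term $w$ of type (b) or (c) is replaced by $w\,1(|w|\le(nM)^\varepsilon)$. By \eqref{eq:sizes}, the error is $O((nM)^{-\infty})$ in the seminorm $|\cdot|_\rho$. For type (a) we have $V=V_0$ on the support, and
\[
\dG(t_{k,z})=\sum_{p,p'}\langle\phi_p,t_{k,z}\phi_{p'}\rangle\,a^*(f_{z,p})a(f_{z,p'}),
\qquad|\langle\phi_p,t_{k,z}\phi_{p'}\rangle|\le C[p']^2[p-p']^{-s}.
\]
We restrict the sum to $|p|,|p'|\le P=(nM)^{\varepsilon/6}$. The result has norm at most $CP^5\le(nM)^\varepsilon$. The error in $|\cdot|_\rho$ is again $O((nM)^{-\infty})$: use \eqref{eq:local} if $|p'|>P/2$, and the decay of the coefficients otherwise.

Let $H_n$ be the sum of the truncated kept terms. It belongs to $\A(B_{4^n})$ and does not depend on the trap or on $\beta$. The following facts hold, with a constant $C_0\ge1$.
\begin{enumerate}
\item[(G1)] For given $k$ and $M$ there are at most $CM^3$ nonzero terms of types (a) and (b). Each is supported in a set of diameter at most $C_0/M$, within bounded $d$-distance of the sphere $|x|=2^k$.
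\item[(G2)] If $1/M\le b\le1$, at most $C(bM)^3$ terms of types (a) and (b) with ratio $M$ meet a given $d$-ball of radius $b$.
\item[(G3)] A kept term $w_{k,l}$ is supported in a set of diameter at most $C_0(\log n)^2$.
\end{enumerate}
Indeed, near $|x|=2^k$ the metric $d$ is comparable to $2^{-k}$ times the Euclidean metric.

Let $K$ be the sum of the terms with $k>n$. Its one-body part is defined by closing the form $\int\sum_{k>n}\theta_k(|\nabla u|^2+V|u|^2)$ on $C_c^\infty$. Its interaction part is bounded for each particle number. Thus $K$ is self-adjoint and affiliated with the even part of $\A(\{|x|\ge2^{n-2}\})$. By local elliptic regularity, the domain of $h$ is contained in that of the one-body part of $K$. So the eigenvectors of $H$ with fixed particle number lie in the domain of
\[
H^\sharp=H_n+K .
\]

\begin{lemma}\label{lem:unitary}
Let $D_t=e^{-itH}-e^{-itH^\sharp}$. Then $|D_t|_\rho\le|t|\,O(n^{-\infty})$.
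\end{lemma}

\begin{proof}
By \eqref{eq:sizes}, the dropped terms contribute at most $Cn2^{-(\log n)^2/2}$ to $|H-H^\sharp|_\rho$. By (G1) and (G3), the truncation errors contribute at most $C\sum_Mn^2M^3(nM)^{-s}$, with $M$ running over the powers of two. Hence $|H-H^\sharp|_\rho=O(n^{-\infty})$. For an eigenvector $\psi$ of $H$ we have $\|D_t\psi\|\le|t|\,\|(H-H^\sharp)\psi\|$. Square this and sum with the Gibbs weights.
\end{proof}

\subsection{Adding one group of scales}

From now on the estimates are in operator norm. Call a bounded even self-adjoint operator $G$ \emph{$(t,\ell,\eta)$-local} if the following holds for every measurable $X\subset\R^3$. There is a norm-continuous family of even unitaries $u_s\in\A(X^\ell)$, $|s|\le t$, with $u_0=1$, such that
\begin{equation}\label{eq:def}
\|e^{is(G+K')}Ae^{-is(G+K')}-u_sAu_s^*\|\le\eta\|A\|
\end{equation}
for all $A\in\A(X)$ and all self-adjoint $K'$ affiliated with the even part of $\A(\R^3\setminus X^\ell)$.

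The property persists when $t$ is decreased or $\ell$ and $\eta$ are increased. The operator $0$ is $(t,0,0)$-local. Applying the definition to $X,X^\ell,X^{2\ell},\dots$ in turn shows that
\begin{equation}\label{eq:compose}
(t,\ell,\eta)\text{-local implies }(qt,q\ell,q\eta)\text{-local for every }q\in\mathbb N.
\end{equation}

\begin{lemma}\label{lem:step}
Let $G$ be $(t,b,\eta)$-local. Let $h_i\in\A(Z_i)$ be finitely many even self-adjoint operators with $\operatorname{diam}Z_i\le b$. Suppose that $t\sum_i\|h_i\|\le\Gamma$ with $\Gamma\ge1$, and that
\begin{equation}\label{eq:rate}
t\sum_{i:\,Z_i\cap B\ne\emptyset}\|h_i\|\le1\qquad\text{for every $d$-ball $B$ of radius $4b$.}
\end{equation}
Then for every $q\in\mathbb N$, the operator $G+\sum_ih_i$ is $\big(t,\,10qb,\,C\Gamma^3(\eta+2^q/q!)\big)$-local. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Put $\ell=10qb$. Fix $X$, $A\in\A(X)$ with $\|A\|\le1$, and $K'$ as in \eqref{eq:def}. Let $I$ be the set of $i$ for which $Z_i$ meets $X^{\ell-2b}$. For $i\in I$ we have $Z_i^b\subset X^\ell$. By the hypothesis on $G$, the evolution of $h_i$ under $G+K'$ is within $\eta\|h_i\|$ of a norm-continuous, even, self-adjoint $h_i(s)\in\A(Z_i^b)$ with the same norm as $h_i$. Likewise the evolution of $A$ is within $\eta$ of $v_sAv_s^*$, with $v_s\in\A(X^b)$. Neither $h_i(s)$ nor $v_s$ depends on $K'$.

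Pass to the interaction picture with respect to $G+K'$. The evolution of $A$ under $G+K'+\sum_{i\in I}h_i$ is then within $(1+2\Gamma)\eta$ of $\U_sv_sAv_s^*\U_s^*$, where
\[
\partial_s\U_s=i\,\U_s\sum_{i\in I}h_i(s),\qquad\U_0=1 .
\]
Let $\tilde\U_s$ be generated in the same way by those terms for which $Z_i$ meets $X^{\ell/2}$. The sets $Z_i^b$ have diameter at most $3b$. Those of the omitted terms have distance at least $\ell/2-2b\ge3qb$ from $X^b$. By \eqref{eq:rate}, Lemma \ref{lem:finite} applies, and replacing $\U_s$ by $\tilde\U_s$ costs at most $C\Gamma^22^q/q!$.

Put $u_s=\tilde\U_sv_s\in\A(X^{\ell/2+2b})$. The terms $h_i$ with $i\notin I$ commute with $u_sAu_s^*$. By Duhamel's formula, adding them to the generator multiplies the error by at most $1+2\Gamma$.
\end{proof}

\subsection{Iterating over the scales}

\begin{proposition}\label{prop:Hn}
$H_n$ is $(n^{1-\delta},\,n/4,\,O(n^{-\infty}))$-local.
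\end{proposition}

\begin{proof}
Put $m_1=n^{\delta/4}$ and $m_{j+1}=m_j^{11/10}$. For $j\ge1$, let class $j$ consist of the truncated terms with $m_j<M\le m_{j+1}$. Class $0$ consists of those with $M\le m_1$. Let $G_j$ be the sum of the terms in classes $j,j+1,\dots$. For $j\ge1$ put
\[
t_j=m_j^{-1/3},\quad b_j=C_0/m_j,\quad q_j=\lceil(\log m_j)^2\rceil,\quad\eta_j=e^{-(\log m_j)^2}.
\]
We claim that $G_j$ is $(t_j,10q_jb_j,\eta_j)$-local for all $j\ge1$. For large $j$ this holds because $G_j=0$. We proceed by downward induction. Each inequality below holds once $m_j$ exceeds a constant depending only on $\delta$ and the constants in (G1) and (G2), and hence for all $j\ge1$ when $n$ is large.

Assume the claim for $j+1$, and apply \eqref{eq:compose} with $q=\lceil m_j^{1/30}\rceil\ge t_j/t_{j+1}$. Since
\[
10q\,q_{j+1}b_{j+1}\le Cm_j^{1/30-11/10}(\log m_j)^2\le b_j,
\]
the operator $G_{j+1}$ is $(t_j,b_j,q\eta_{j+1})$-local.

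A term of class $j$ has support of diameter at most $b_j$. As $n\le M^{4/\delta}$, its norm is at most $(nM)^\varepsilon\le M^{1/80}\le m_j^{1/50}$. By (G2), the terms of class $j$ that meet a $d$-ball of radius $4b_j$ have total norm at most
\[
C(m_{j+1}/m_j)^3m_j^{1/50}=Cm_j^{8/25}\le m_j^{1/3}.
\]
This is \eqref{eq:rate}. By (G1), we may take $\Gamma=m_j^{c}$ with $c$ depending only on $\delta$. Lemma \ref{lem:step} gives the claim for $j$, because $\eta_{j+1}=e^{-1.21(\log m_j)^2}$ and therefore
\[
Cm_j^{3c}\big(q\eta_{j+1}+2^{q_j}/q_j!\big)\le\eta_j .
\]

It remains to add class $0$. Put $b_0=C_0(\log n)^2$ and $t_0=n^{-4\delta/5}\le t_1$. Then $G_1$ is $(t_0,b_0,O(n^{-\infty}))$-local. The terms of class $0$ that meet a $d$-ball of radius $4b_0$ have only $O(b_0)$ different shell indices. By (G1) and (G3), their total norm is at most
\[
Cb_0\big(m_1^3+(\log n)^2\big)n^{2\varepsilon}\le n^{4\delta/5}.
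\]
Here $\Gamma$ is at most a power of $n$. Lemma \ref{lem:step} with $q=\lceil(\log n)^2\rceil$ shows that $H_n=G_0$ is $(t_0,C(\log n)^4,O(n^{-\infty}))$-local. Finally, apply \eqref{eq:compose} with $q=\lceil n^{1-\delta/5}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The $d$-distance between $B_{2^{n/2}}$ and $\{|x|\ge2^{n-2}\}$ exceeds $n/4$. Apply Proposition \ref{prop:Hn} once with $K'=K$ and once with $K'=0$. For $A$ and $t$ as in the theorem, this gives
\[
\|e^{itH^\sharp}Ae^{-itH^\sharp}-\tau^{(n)}_t(A)\|=O(n^{-\infty})\|A\|.
\]
Consequently
\begin{equation}\label{eq:split}
\tau_t(A)-\tau_t^{(n)}(A)=D_t^*Ae^{-itH}+e^{itH^\sharp}AD_t+O(n^{-\infty})\|A\| ,
\end{equation}
with the last term estimated in operator norm. Multiply by $\rho^{1/2}$ on both sides, and use $\|XY\|_1\le\|X\|_2\|Y\|_2$ and Lemma \ref{lem:unitary}.
\end{proof}

\section{The infinite system. Proofs of Theorems \ref{thm:LR} and \ref{thm:main}}

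In this section $\beta$ is fixed. Since $D_t^*=D_{-t}$ and $e^{-itH}$ commutes with $\rho$, \eqref{eq:split} also gives
\begin{equation}\label{eq:strong}
|\tau_t(A)-\tau_t^{(n)}(A)|_\rho\le|D_{-t}A|_\rho+O(n^{-\infty})\|A\|.
\end{equation}
To use this, we need to know that multiplication by $A$ from the right preserves smallness. The following standard consequence of the KMS property provides this.

\begin{lemma}\label{lem:right}
For bounded $A$ and $Y$ and every $E>0$,
\begin{equation}\label{eq:right}
|YA|_\rho\le E^{-1}|[H,A]|_\rho\,\|Y\|+e^{\beta^2E^2/4}\|A\|\,|Y|_\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $A_E=E\pi^{-1/2}\int e^{-E^2t^2}\tau_t(A)\dd t$. Since $|\tau_t(A)-A|_\rho\le|t|\,|[H,A]|_\rho$, we have $|A-A_E|_\rho\le E^{-1}|[H,A]|_\rho$. Shifting the argument of the Gaussian by $i\beta/2$ gives $A_E\rho^{1/2}=\rho^{1/2}\tilde A$ with $\|\tilde A\|\le e^{\beta^2E^2/4}\|A\|$. Hence $|YA_E|_\rho\le\|\tilde A\|\,|Y|_\rho$.
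\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LR}]
Let $n$ be the largest integer with $4^n\le|x|/2$, and construct $H_n$ with $\delta/2$ in place of $\delta$. For large $|x|$ we have $(\log|x|)^{1-\delta}\le n^{1-\delta/2}$. Put
\[
Y=\tau_t(a(f))-\tau^{(n)}_t(a(f)),\qquad B=a^\#(g(\cdot-x)).
\]
By \eqref{eq:comm}, \eqref{eq:right} and Lemma \ref{lem:unitary}, the right side of \eqref{eq:strong} with $A=a(f)$ tends to zero uniformly. So $|Y|_\rho\to0$, and therefore $|BY|_\rho\to0$. A second use of \eqref{eq:comm} and \eqref{eq:right} gives $|YB|_\rho\to0$. Finally, $\tau^{(n)}_t(a(f))$ is an odd element of $\A(B_{4^n})$ and anticommutes with $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We write $|\cdot|_j$ for $|\cdot|_{\rho_j}$.

\emph{Compactness.} Fix $R$. Use the construction \eqref{eq:c} on a large cube, with a cutoff equal to one on $B_R$. The fields $c$ generate a type I factor containing $\A(B_R)$. By \eqref{eq:window} and \eqref{eq:local}, the probability that some Fourier mode of $c$ with $|p|>P$ is occupied tends to zero as $P\to\infty$, uniformly in $j$. The complementary event is a projection of finite rank in this factor. So the density matrices of the $\omega_j$ on the factor form a relatively compact set in trace norm. A diagonal argument gives the subsequence. Its limit is normal on each $\A(B_R)$.

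\emph{Right multiplication.} Call a bounded sequence $(X_j)$ of operators \emph{admissible} if for each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:adm}
|YX_j|_j\le\eta\|Y\|+C_\eta|Y|_j\qquad\text{for all bounded $Y$ and all large $j$.}
\end{equation}
Sums and products of admissible sequences are admissible. So is $(\tau^j_t(X_j))$, because $|\cdot|_j$ is invariant under $\tau^j_t$. By \eqref{eq:comm} and \eqref{eq:right}, the constant sequences $a^\#(f)$ with $f\in C_c^\infty$ are admissible, and hence so are the polynomials in them. Given $A\in\mathfrak A$ and $\eta>0$, local normality provides such a polynomial $A'$ with $\omega((A-A')^*(A-A'))<\eta^2$. Then $|A-A'|_j<\eta$ for large $j$. Thus every $A\in\mathfrak A$ is admissible. By \eqref{eq:strong} and Lemma \ref{lem:unitary}, for every $t_*>0$,
\begin{equation}\label{eq:key}
\lim_{n\to\infty}\ \limsup_{j\to\infty}\ \sup_{|t|\le t_*}|\tau^j_t(A)-\tau^{(n)}_t(A)|_j=0 .
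\end{equation}
This holds first for local $A$, and then for all $A\in\mathfrak A$ by norm approximation.

\emph{Convergence.} By \eqref{eq:key}, the vectors $\pi(\tau^{(n)}_t(A))\Omega$ form a Cauchy sequence, uniformly for $|t|\le t_*$. By \eqref{eq:adm}, the same is true with $\Omega$ replaced by $\pi(B)\Omega$, $B\in\mathfrak A$. The operators are uniformly bounded, so they converge strongly to some $A(t)\in\mathfrak M$. The limit is strongly continuous in $t$, and $A(t)^*=(A^*)(t)$.

For $A_1,\dots,A_k\in\mathfrak A$, the difference $\prod_l\tau^j_{t_l}(A_l)-\prod_l\tau^{(n)}_{t_l}(A_l)$ equals
\[
\sum_l\Big(\prod_{i<l}\tau^{(n)}_{t_i}(A_i)\Big)\big(\tau^j_{t_l}(A_l)-\tau^{(n)}_{t_l}(A_l)\big)\Big(\prod_{i>l}\tau^j_{t_i}(A_i)\Big).
\]
The last factor in each summand is admissible. Letting $j\to\infty$ and then $n\to\infty$, we obtain from \eqref{eq:key}
\begin{equation}\label{eq:corr}
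\lim_{j\to\infty}\omega_j\big(\tau^j_{t_1}(A_1)\cdots\tau^j_{t_k}(A_k)\big)=\langle\Omega,A_1(t_1)\cdots A_k(t_k)\Omega\rangle .
\end{equation}

\emph{The group.} The left side of \eqref{eq:corr} is invariant under a common shift of all the times. The vectors $A_1(t_1)\cdots A_k(t_k)\Omega$ span a dense subspace, since $A(0)=\pi(A)$. Hence
\[
\mathsf U_t\,A_1(t_1)\cdots A_k(t_k)\Omega=A_1(t_1+t)\cdots A_k(t_k+t)\Omega
\]
defines a strongly continuous unitary group that fixes $\Omega$. It satisfies $\mathsf U_t\pi(A)\mathsf U_t^*=A(t)\in\mathfrak M$ for all $t$. Therefore $\alpha_t=\mathsf U_t\,\cdot\,\mathsf U_t^*$ is a $\sigma$-weakly continuous group of automorphisms of $\mathfrak M$, and (i) and (ii) hold.

\emph{The KMS condition.} By \cite[Prop.~5.3.12]{BR}, this condition is equivalent to
\[
\int F(t)\langle\Omega,A\alpha_t(B)\Omega\rangle\dd t=\int F(t+i\beta)\langle\Omega,\alpha_t(B)A\Omega\rangle\dd t
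\]
for all $A,B\in\mathfrak M$ and all $F$ whose Fourier transform lies in $C_c^\infty(\R)$. The corresponding identity holds for each pair $(\omega_j,\tau^j)$. For $A,B\in\pi(\mathfrak A)$ it passes to the limit, by \eqref{eq:corr} and dominated convergence. Both sides depend continuously on the vectors $A\Omega$, $A^*\Omega$, $B\Omega$ and $B^*\Omega$. So the identity extends to $\mathfrak M$ by Kaplansky's density theorem.
\end{proof}

\appendix
\section{The finite-range estimate}

For completeness we prove the version of the usual Lieb-Robinson estimate \cite{LR,NSY} that was used in Lemma \ref{lem:step}.

\begin{lemma}\label{lem:finite}
Let $h_i(s)\in\A(Y_i)$, $|s|\le t$, be finitely many norm-continuous families of even self-adjoint operators, with $\|h_i(s)\|\le g_i$ and $\operatorname{diam}Y_i\le b$. Suppose that
\[
t\sum_ig_i\le\Gamma,\qquad t\sum_{i:\,Y_i\cap Y_k\ne\emptyset}g_i\le1\quad\text{for all }k .
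\]
Let $\partial_s\U_s=i\,\U_s\sum_ih_i(s)$ with $\U_0=1$. Define $\tilde\U_s$ in the same way after omitting some terms, all of which satisfy $d(Y_i,X)\ge qb>0$, where $q\in\mathbb N$. Then for $A\in\A(X)$ and $|s|\le t$,
\[
\|\U_sA\U_s^*-\tilde\U_sA\tilde\U_s^*\|\le C\Gamma^2\frac{2^q}{q!}\|A\| .
\]
\end{lemma}

\begin{proof}
Take $0\le s'\le s$; negative times are treated in the same way. Put $\gamma_{s',s}(A)=\tilde\U_{s'}^*\tilde\U_sA\tilde\U_s^*\tilde\U_{s'}$. Let $B\in\A(Y)$ be even, with $d(X,Y)\ge qb$. Let $c_Z(s)$ be the supremum of $\|[\gamma_{s',s}(A),B]\|$ over the unit ball of $\A(Z)$. Differentiate the commutator in $s$ and use the Jacobi identity. One of the two resulting terms preserves the norm, and the other gives
\[
c_Z(s)\le c_Z(s')+2\sum_{i:\,Y_i\cap Z\ne\emptyset}g_i\int_{s'}^sc_{Y_i}(s'')\dd s'' .
\]
Here $c_Z(s')\le2\|B\|$, and $c_Z(s')=0$ if $Z\cap Y=\emptyset$. A chain of overlapping sets $Y_i$ that joins $X$ to $Y$ has at least $q$ members. Iteration therefore yields
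\[
c_X(s)\le2\|B\|\,\Gamma\sum_{k\ge q}\frac{2^k}{k!}\le C\Gamma\frac{2^q}{q!}\|B\|.
\]
The derivative of $\U_{s'}\gamma_{s',s}(A)\U_{s'}^*$ with respect to $s'$ has norm at most $\sum\|[h_i(s'),\gamma_{s',s}(A)]\|$, where the sum is over the omitted terms. Integrating over $0\le s'\le s$ proves the lemma.
\end{proof}

\end{document}
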